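\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}

\title{How singular are the moduli of bialgebras?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Pts}{\mathcal{P}}
\newcommand{\Lns}{\mathcal{L}}
\newcommand{\bialg}{\mathbf{Bialg}}
\newcommand{\hopf}{\mathbf{Hopf}}
\newcommand{\grp}{\mathbf{Grp}}
\newcommand{\rep}{\mathbf{Rep}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tG}{\widetilde{\Gamma}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

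\begin{document}

\begin{abstract}
We show that every singularity of finite type over $\Z$ occurs in the moduli of finite-dimensional bialgebras, every one over $\Z/N$ in the moduli of Hopf algebras, and every one over $\F_p$ in the moduli of finite group schemes.
\end{abstract}

\maketitle

\section{Introduction}

Semisimple Hopf algebras over $\mathbb{C}$ do not deform \cite{St}, and neither do fusion categories \cite{ENO}. In characteristic $p$, a Hopf algebra which is both semisimple and cosemisimple lifts uniquely to the Witt vectors \cite{EG}. Near such a Hopf algebra, the scheme cut out by the bialgebra axioms in the space of structure constants is as simple as it could be.

Without semisimplicity the picture changes. Group schemes of order $p$ are governed by the equation $ab=p$ \cite{TO}, whose special fibre is singular. There is a non-commutative group scheme of order $p^2$ which does not lift to characteristic zero \cite{OM}.

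Gerstenhaber and Schack \cite{GS} constructed a cohomology theory which contains the infinitesimal deformations of a bialgebra and the obstructions to extending them; see \cite{CY}, \cite{BD} for monoidal categories. These theories say where the obstructions live. They do not say which systems of equations can actually arise from them.

For many moduli spaces of algebraic geometry this question was answered by Vakil \cite{V}: they satisfy {\em Murphy's law}, that is, every singularity of finite type over $\Z$ occurs on them, up to smooth parameters. Objects of finite length are not covered by his results. For Hilbert schemes of points, Jelisiejew \cite{J} proved a weaker form of the law, up to retraction. We know of no statement of either kind for bialgebras.

We will prove that {\em finite-dimensional bialgebras satisfy Murphy's law}. More precisely:

1) every singularity of finite type over $\Z$ occurs on the scheme of bialgebra structures of some rank;

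2) if it is killed by a positive integer, then it occurs at a Hopf algebra;

3) if it is killed by a prime, then it occurs in the moduli of finite group schemes.

Moreover, in 1) and 2) the smooth parameters can be removed altogether. If deformations are counted up to Drinfeld's twists, which do not change the monoidal category of modules, then the deformation space is {\em exactly} the prescribed formal germ.

Hopf algebras in characteristic zero are not covered. Our method gives only smooth points there, and we do not know which singularities they can have. For group schemes some restriction on the characteristic is necessary, since in characteristic zero they are \'etale.

Here is the idea. The monoid algebra of a finite monoid $\Gamma$ may have many deformations as an algebra, but it has none as a bialgebra, because its group-like elements cannot move. On the other hand, the representations of $\Gamma$ can move, and their moduli can be very singular. For example, consider two composable linear maps
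$$
k\stackrel{a}{\longrightarrow}k^3\stackrel{b}{\longrightarrow}k .
$$
If they are non-zero, they define a point and a line in the projective plane. The point lies on the line when $ba=0$, and this relation makes sense in a finite monoid with zero. By the constructions of von Staudt and Mn\"ev \cite{Mn}, incidences of points and lines can express any system of polynomial equations.

To pass from a representation $V$ of $\Gamma$ to a bialgebra, we take a cross product of $\Gamma$ with the exterior algebra of $V$. For groups such Hopf algebras are familiar, see \cite{AEG}. We add one more group-like element $z$, of large prime order, which acts on $V$ by a scalar. The main step is to show that this bialgebra has no deformations other than twists and deformations of $V$. After a twist, $z$ remains group-like in any deformation. Conjugation by $z$ then grades the deformation, and the grading forces everything else.

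The paper is arranged as follows. We first recall twists and the complex which controls them. Next, we encode an arbitrary affine scheme in the representations of a finite monoid or a finite group. After that we formulate the theorem, construct the bialgebras, and compute their deformations. The last section contains applications to obstructions and to lifting.

\section{Conventions, notations}

\subsubsection{Rings and bialgebras}
Base rings are commutative. Bialgebras over a ring are free modules of finite rank over it. All schemes are of finite type over $\Z$.

\subsubsection{Small extensions}\label{small}
The letter $R$ denotes an Artin local ring, $\m$ its maximal ideal, and $k$ its residue field. A {\em small extension} is a surjection $R\to\bar R=R/I$ with $I\subset\m$ and $\m I=0$. If $M'$ is a free $R$-module and $M=M'\otimes_Rk$, we identify $IM'$ with $I\otimes_kM$.

We use the infinitesimal criterion \cite[17.14.2]{EGA}. A morphism $Y\to X$ is smooth at $y$ if the following holds for all small extensions: given an $\bar R$-point of $Y$ supported at $y$, every lift of its image to $X(R)$ comes from a lift to $Y(R)$.

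\subsubsection{Singularities}
Following \cite{V}, we say that pointed schemes $(X,x)$ and $(X',x')$ have {\em the same singularity} if there is a pointed scheme $(Y,y)$ with pointed morphisms to both of them which are smooth at $y$. Taking fibre products, one sees that this is an equivalence relation.

\subsubsection{Roots of unity}\label{roots}
Let $\ell$ be an odd prime and $\zeta$ a primitive $\ell$-th root of unity. Set $\Omega=\Z[\zeta,1/\ell]$, and let $\mu_\ell$ be the group generated by $\zeta$.

The ring $\Omega$ is \'etale over $\Z$. Hence a map $\Omega\to k$ or $\Omega\to\bar R$ lifts uniquely to $R$. An $\Omega$-module with an action of $\mu_\ell^r$ is the direct sum of its weight spaces, and this decomposition commutes with base change.

\section{Bialgebras and their twists}

\subsubsection{Quasi-bialgebras}
We recall some definitions from \cite{Dr}. A {\em quasi-bialgebra} is an associative unital algebra $H$ with algebra maps $\Delta:H\to H\otimes H$ and $\eps$, where $\eps$ is a counit for $\Delta$, and with an invertible element $\Phi\in H^{\otimes3}$. The conditions are
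$$
(1\otimes\Delta)\Delta(h)=\Phi\cdot(\Delta\otimes1)\Delta(h)\cdot\Phi^{-1},
$$
$$
(1\otimes1\otimes\Delta)(\Phi)\cdot(\Delta\otimes1\otimes1)(\Phi)
=(1\otimes\Phi)\cdot(1\otimes\Delta\otimes1)(\Phi)\cdot(\Phi\otimes1),
$$
and that $\eps$, applied to any one factor of $\Phi$, gives $1$. A bialgebra is a quasi-bialgebra with $\Phi=1$.

\subsubsection{Twists}\label{twists}
Set $C^r(H)=(\ker\eps)^{\otimes r}$. A {\em twist} is an invertible element $J\in1+C^2(H)$. It defines a quasi-bialgebra $H^J$, with the same product and counit, by
$$
\Delta^J(h)=J\Delta(h)J^{-1},\qquad
\Phi^J=(1\otimes J)\cdot(1\otimes\Delta)(J)\cdot\Phi\cdot(\Delta\otimes1)(J)^{-1}\cdot(J\otimes1)^{-1}.
$$
We have $(H^J)^{J'}=H^{J'J}$. No cocycle condition is imposed on $J$, so twists always lift along small extensions.

Let $u\in H$ be a unit with $\eps(u)=1$. Conjugation by $u$ is then an isomorphism
\begin{equation}\label{gauge}
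H^J\to H^{J'},\qquad J'=(u\otimes u)\,J\,\Delta(u)^{-1}.
\end{equation}

\subsubsection{The cobar complex}
Let $H$ be a bialgebra over a field $k$. The spaces $C^r(H)$ form a complex with differential
$$
\partial x=1\otimes x+\sum_{i=1}^r(-1)^i\Delta_i(x)+(-1)^{r+1}x\otimes1,
$$
where $\Delta_i$ is $\Delta$ applied to the $i$-th factor. Its cohomology is $\Ext_{H^*}(k,k)$, where the dual algebra $H^*$ acts on $k$ by evaluation at $1$.

\begin{Lemma}\label{cobar}
Let $R\to R/I$ be a small extension, and let $H'$ be a quasi-bialgebra over $R$ with $\Phi\equiv1$ modulo $I$. Set $H=H'\otimes_Rk$. Then $\Phi=1+\varphi$, where $\varphi\in I\otimes C^3(H)$ is a cocycle. Twisting by $1+j$, where $j\in I\otimes C^2(H)$, replaces $\varphi$ with $\varphi+\partial j$.
\end{Lemma}

\begin{proof}
As $I^2=0$, the second axiom for $\Phi$ reads $\partial\varphi=0$. For the same reason,
$$
\Phi^{1+j}=1+\varphi+1\otimes j+(1\otimes\Delta)j-(\Delta\otimes1)j-j\otimes1 .\qedhere
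$$
\end{proof}

\section{Some projective geometry}

Fix a non-empty affine scheme $S$. We are going to construct a finite monoid whose representations are parametrized by $S$. The first step is the classical one which underlies Mn\"ev's theorem \cite{Mn}, \cite{V}. It is shorter here because we allow points and lines to coincide. Configurations were turned into representations (of infinite groups) by Kapovich and Millson \cite{KM}.

\subsection{Configurations}

\subsubsection{}
By introducing variables for intermediate results, we can present $S$ by variables $x_1,\ldots,x_r$, the equations $x_1=0$ and $x_2=1$, and finitely many equations of the form
\begin{equation}\label{ternary}
x_c=x_ax_b+x_d .
\end{equation}

\subsubsection{}
Define a finite set $\Pts$ of names of points, a finite set $\Lns$ of names of lines, and a set of {\em incident} pairs in $\Pts\times\Lns$. In the list below, $AB$ denotes a line declared incident to the points $A$ and $B$. Likewise, $L\cap L'$ denotes a point declared incident to the lines $L$ and $L'$. We take:

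--- four points $O,E,X,Y$ and the lines $XY$, $OE$, $OY$, $EY$;

--- points $D_1=O,\ D_2=E,\ D_3,\ldots,D_r$ incident to $OE$, and all the lines $D_aX$, $D_aY$;

--- for each equation (\ref{ternary}), the points
$$
A=D_aX\cap EY,\qquad A'=OA\cap XY,\qquad B=D_dX\cap OY,\qquad C=BA'\cap D_bY
$$
and the lines $OA$, $BA'$. In addition, we declare $C$ incident to $D_cX$.

A {\em realization} over a ring assigns points and lines of $\mathbb{P}^2$ to these names so that the declared incidences hold. We impose two open conditions: in every fibre no three of $O,E,X,Y$ are collinear, and no $D_a$ lies on $XY$.

\begin{Lemma}\label{staudt}
The scheme of realizations is $\PGL_3\times S$.
\end{Lemma}

\begin{proof}
There is a unique projective transformation which makes $O=(0,0)$ and $E=(1,1)$, and makes $X$ and $Y$ the horizontal and the vertical points at infinity. We then have $D_a=(x_a,x_a)$ for certain elements $x_a$ of the base ring.

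Each further line joins two points which are distinct in every fibre, and each further point lies on two lines which are distinct in every fibre. So they are all uniquely determined. Namely, $A=(1,x_a)$, the point $A'$ is the direction of slope $x_a$, $B=(0,x_d)$, and $C=(x_b,x_ax_b+x_d)$. The additional incidence is the equation (\ref{ternary}).
\end{proof}

\subsection{Representations of a quiver}

\subsubsection{}\label{quiver}
Consider the quiver with vertices $\Pts\sqcup\{*\}\sqcup\Lns$ and arrows $a_P:P\to*$ and $b_L:*\to L$. Let $\Pi$ be its path ring over $\Z$ modulo the relations $b_La_P=0$ for incident pairs $(P,L)$. Denote by $e_i$ the idempotent of the vertex $i$.

Put a free module of rank $3$ at $*$, and one of rank $1$ at each other vertex. Let $n$ be the total rank. A representation of $\Pi$ with these ranks is a collection of vectors $a_P$ and covectors $b_L$ satisfying the relations.

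Let $\Q$ be the scheme of those representations in which all $a_P$ and $b_L$ vanish nowhere and define a realization. It is a torsor under a split torus over $\PGL_3\times S$. Thus we have a smooth surjective morphism
$$
\pi:\Q\to S .
$$

\subsubsection{}\label{orbits}
The group $G=\GL_3\times\mathbb{G}_m^{\Pts\sqcup\Lns}$ acts on $\Q$ by changes of bases, and $\pi$ is invariant.

Conversely, let two points of $\Q(R)$ have the same image in $S(R)$ and the same reduction modulo $\m$. Then they differ by an element of $G(R)$ congruent to $1$ modulo $\m$. Indeed, their components in $\PGL_3(R)$ differ by an element congruent to $1$. Lift it to an element of $\GL_3(R)$ congruent to $1$, and apply this lift. The two points now lie in one fibre of the torsor.

\subsection{A finite monoid and a finite group}

\subsubsection{}
For a finite monoid $\Gamma$, let $\rep_n(\Gamma)$ be the $\Omega$-scheme of unital homomorphisms from $\Gamma$ to $n\times n$ matrices. We will use two choices of $\Gamma$.

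{\em The monoid.} Let $\Gamma\subset\Pi$ consist of $0$, $1$, and all paths, including the $e_i$.

{\em The group.} Suppose that $N=0$ on $S$, where $N$ is a positive integer prime to $\ell$. The ring $\Pi\otimes\Omega/N$ is finite. Let $T$ be its subgroup of units of the form $\sum t_ie_i$, where $t_i\in\mu_\ell$. Let $\Gamma$ be the group of units generated by $T$ and by the elements $1+\alpha$, where $\alpha$ is an arrow.

In either case a point $q$ of $\Q\otimes\Omega$ restricts to a representation $\rho_q$ of $\Gamma$. Recovering a ring from the deformations of a group generated by elementary matrices is the idea of \cite{Do}, \cite{EM}; the next statement is a version of it for our finite group.

\begin{Proposition}\label{reps}
For either choice of $\Gamma$:

1) the morphism
$$
\GL_n\times(\Q\otimes\Omega)\to\rep_n(\Gamma),\qquad (u,q)\mapsto u\rho_qu^{-1},
$$
is smooth;

2) if $R$ is an $\Omega$-algebra, $q,q'\in\Q(R)$, and $\rho_q\cong\rho_{q'}$, then $\pi(q)=\pi(q')$.
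\end{Proposition}

\begin{proof}
1) Since $\GL_n$ is smooth, it suffices to take a representation $\rho$ over $R$ which lifts $\rho_{\bar q}$ along a small extension, and to show that $\rho=\rho_q$ in some basis which lifts the given one. The open conditions defining $\Q$ will hold automatically.

Let $\Gamma$ be the monoid. The idempotent $\rho(0)$ vanishes modulo $I$, so it is zero. Hence the $\rho(e_i)$ are orthogonal idempotents. Their sum is an idempotent congruent to $1$, so it equals $1$. Lift the given bases to their images. The operators $\rho(a_P)$ and $\rho(b_L)$ now form the desired point $q$.

Let $\Gamma$ be the group. Denote by $\chi_i$ the character $t\mapsto t_i$ of $T$. These are the only weights of $\rho$, so $R^n=\bigoplus V_i$, and we lift the given bases to the $V_i$. Fix an arrow $\alpha:i\to j$. The elements $1+t\alpha$, $t\in\mu_\ell$, are conjugate to $1+\alpha$ under $T$. Write
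$$
\rho(1+t\alpha)=\sum_{m\in\Z/\ell}t^mX_m .
$$
The operator $X_m$ has weight $(\chi_j/\chi_i)^m$. This is a ratio of two of our characters only for $m=0,\pm1$. So the other $X_m$ vanish, and
$$
X_1\in\hom(V_i,V_j),\qquad X_{-1}\in\hom(V_j,V_i).
$$

The elements $1+t\alpha$ commute with each other, hence so do the $X_m$. As $X_1X_{-1}\in\End V_j$ and $X_{-1}X_1\in\End V_i$, both products are zero. Modulo $\m$, the map $X_1:V_i\to V_j$ is a non-zero vector or covector. It is therefore injective or surjective, and $X_{-1}=0$.

Next, $\prod_t(1+t\alpha)=1$, because $\alpha^2=0$ and $\sum_t t=0$. Applying $\rho$ and using $X_1^2=0$, we get $X_0^\ell=1$. Since $X_0\equiv1$ modulo $I$ and $\ell$ is invertible, $X_0=1$. Thus $\rho(1+\alpha)=1+X_\alpha$, where $X_\alpha\in\hom(V_i,V_j)$.

If $P$ and $L$ are incident, then $1+a_P$ and $1+b_L$ commute, whence $X_{b_L}X_{a_P}=0$. So the $X_\alpha$ form a point $q\in\Q(R)$. In particular, $S(R)$ is non-empty and $N=0$ in $R$. The representations $\rho$ and $\rho_q$ agree on the generators of $\Gamma$.

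2) An isomorphism of representations commutes with the $e_i$, or with $T$, and with the arrows. It is therefore an element of $G(R)$ which carries $q$ to $q'$.
\end{proof}

\section{Schemes of bialgebra structures}

\subsubsection{}
The bialgebra structures on a free module of rank $d$ with a chosen basis form an affine scheme $\bialg_d$. A bialgebra has an antipode if and only if convolution with the identity is an invertible operator on $\End H$. Hence the Hopf algebras form an open subscheme $\hopf_d\subset\bialg_d$.

Let $\grp_d\subset\hopf_d$ be the closed subscheme of cocommutative Hopf algebras. By duality, $[\grp_d/\GL_d]$ is the stack of finite locally free group schemes of order $d$.

\subsubsection{Deformations up to twist}
Let $H$ be a bialgebra over a field $k$, and let $R$ be an Artin local ring with residue field $k$. A {\em deformation} of $H$ is a quasi-bialgebra $H'$ over $R$ with an identification $H'\otimes_Rk=H$. Two deformations $H'$, $H''$ are {\em equivalent} if there are a twist $J$ and an isomorphism $H'\to(H'')^J$, both congruent to $1$ modulo $\m$. Denote the set of equivalence classes by $\Def_H(R)$.

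\subsection{Main Theorem}

\begin{Theorem}\label{main}
Let $S$ be a scheme of finite type over $\Z$, and let $s\in S$.

1) There are $d$ and $b\in\bialg_d$ such that $(\bialg_d,b)$ and $(S,s)$ have the same singularity.

2) If some positive integer vanishes on $S$, one can take $b\in\hopf_d$.

3) If a prime $p$ vanishes on $S$, there are $d$ and $b\in\grp_d$ such that $(\grp_d,b)$ and $(S,s)$ have the same singularity.

4) Let $k$ be an algebraically closed field and $\sigma\in S(k)$. There is a bialgebra $H$ over $k$ with bijections
$$
\Def_H(R)\cong\{x\in S(R)\mid x\equiv\sigma\bmod\m\},
$$
natural in $R$. Every class in $\Def_H(R)$ contains a bialgebra. Under the assumption of 2), one can take these bialgebras, and $H$ itself, to be Hopf algebras.
\end{Theorem}

The proof occupies the next section.

\section{Constructing a bialgebra from a representation}

\subsection{Two constructions}

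Let $\Gamma$ be a finite monoid. Let $\rho$ be its representation on a free module $V$, with basis $v_1,\ldots,v_n$, over an $\Omega$-algebra. We assume $n\geq1$.

\subsubsection{The exterior case}
Let $\tG=\Gamma\times\langle z\rangle\times\langle g\rangle$, where $z$ has order $\ell$ and $g$ has order $2$. Extend $\rho$ to $\tG$ by $\rho(z)=\zeta$ and $\rho(g)=-1$. Let $H(\rho)$ be the algebra generated by $V$ and the monoid $\tG$, with relations
$$
v^2=0,\qquad \gamma v=\rho(\gamma)(v)\,\gamma\qquad(v\in V,\ \gamma\in\tG).
$$
It has a basis consisting of the elements $v_{a_1}\cdots v_{a_r}\gamma$ with $a_1<\cdots<a_r$. Set
$$
\Delta\gamma=\gamma\otimes\gamma,\quad\eps(\gamma)=1,\qquad
\Delta v=v\otimes1+g\otimes v,\quad\eps(v)=0 .
$$
These formulas respect the relations, so $H(\rho)$ is a bialgebra. If $\Gamma$ is a group, it is a Hopf algebra. Note that we do not need to invert $2$.

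\subsubsection{The truncated case}
Suppose that $p=0$ in the base ring. Let $\tG=\Gamma\times\langle z\rangle$, and put $g=1$. Define $H(\rho)$ by the same formulas, except that the relation $v^2=0$ is replaced with
$$
v_av_b=v_bv_a,\qquad v_a^p=0 .
$$
This bialgebra is cocommutative. If $\Gamma$ is a group, it is the group algebra of the finite group scheme $\alpha_p^n\rtimes\tG$. We will use the elements
$$
c(v)=\sum_{i=1}^{p-1}\frac1p\binom pi\,v^i\otimes v^{p-i}.
$$

\subsubsection{}
In both cases $H(\rho)$ is graded by $\deg V=1$ and $\deg\tG=0$. Its top degree $\tau$ is $n$ in the exterior case and $n(p-1)$ in the truncated case. Conjugation by $z$ acts in degree $r$ by $\zeta^r$. From now on we assume that
\begin{equation}\label{large}
\ell>3\tau .
\end{equation}

\begin{Lemma}\label{cohom}
Let $H=H(\rho)$ over a field $k$.

1) The complex $C(k\tG)$ has no cohomology in positive degrees.

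2) In the exterior case, $C(H)$ has no cohomology in degree $3$.

3) In the truncated case, the space of primitive elements of $H$ is $V$. The cocycles $v_a\otimes v_b$, $a<b$, and $c(v_a)$ form a basis of the second cohomology of $C(H)$.
\end{Lemma}

\begin{proof}
1) The dual algebra of $k\tG$ is a product of copies of $k$.

Let now $K\subset H$ be the subalgebra generated by $V$ and $g$. As a coalgebra, $H$ is the direct sum of the $K\gamma$, $\gamma\in\Gamma\times\langle z\rangle$. Hence the cohomology of $C(H)$ is $\Ext_{K^*}(k,k)$.

2) The coproduct of $K$ is
$$
\Delta(v_Ag^e)=\sum_{A=B\sqcup B'}\pm\,v_Bg^{|B'|+e}\otimes v_{B'}g^e ,
$$
with the signs of the shuffles. Thus $K^*$-modules are $\Z/2$-graded modules over the exterior algebra of $V^*$, with $V^*$ odd. The $r$-th term of the Koszul resolution of $k$ is generated in parity $r$. So $\Ext^r_{K^*}(k,k)=0$ for odd $r$.

3) The coalgebra $K$ is a tensor product of $n$ copies of $k[v]/v^p$, whose dual algebra is $k[x]/x^p$. For one copy, each $\Ext^r$ is one-dimensional. In degree $1$ it is spanned by $v$. In degree $2$ it is spanned by the cocycle $c(v)$, which is not a coboundary because $k[v]/v^p$ has no elements of degree $p$. It remains to apply the K\"unneth formula.
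\end{proof}

\subsection{Deformations of $H(\rho)$}

\begin{Proposition}\label{key}
Let $R\to\bar R=R/I$ be a small extension of $\Omega$-algebras, and let $\bar\rho$ be a representation of $\Gamma$ over $\bar R$. Consider either of the two constructions; in the truncated case assume $p=0$ in $\bar R$. Let $H'$ be a quasi-bialgebra over $R$ with $H'/IH'=H(\bar\rho)$.

Then $p=0$ in $R$ in the truncated case. In both cases there are a lift $\rho$ of $\bar\rho$, a twist $J$, and an isomorphism $H(\rho)\to(H')^J$, such that the twist and the isomorphism are congruent to $1$ modulo $I$.
\end{Proposition}

\begin{proof}
Set $H=H'\otimes_Rk$.

{\em Step 1: making $z$ group-like.} Let $y\in H'$ be any lift of $z$. Then $y^\ell=1+i$, where $i\in IH'$ commutes with $y$. The element $z'=y(1-i/\ell)$ is a lift of $z$ with $(z')^\ell=1$. We have $\eps(z')=1$, since $\eps(z')$ is an $\ell$-th root of unity congruent to $1$. Set
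$$
J=\frac1\ell\sum_{r\in\Z/\ell}(z'\otimes z')^r\,\Delta(z')^{-r}.
$$
This is a twist, it is congruent to $1$ modulo $I$, and $J\Delta(z')J^{-1}=z'\otimes z'$. So we may assume that $\Delta z'=z'\otimes z'$. The first axiom of a quasi-bialgebra, applied to $z'$, now says that $\Phi$ commutes with $z'\otimes z'\otimes z'$.

{\em Step 2: the grading.} For $0\leq r<\ell$, let $H'_r$ be the summand on which conjugation by $z'$ acts by $\zeta^r$. It is a free module which reduces to the part of degree $r$ of $H(\bar\rho)$. In particular, $H'_r=0$ for $r>\tau$.

The product, the coproduct, and the counit preserve degrees modulo $\ell$, and $\Phi$ has degree $0$ modulo $\ell$. By (\ref{large}), a sum of at most three degrees which occur is less than $\ell$. Therefore these maps preserve the integer degrees, and $\Phi\in(H'_0)^{\otimes3}$.

{\em Step 3: degree zero.} We have found that $H'_0$ is a quasi-bialgebra which lifts $\bar R\tG$. By Lemmas \ref{cobar} and \ref{cohom}, there is a twist $1+j$, with $j\in I\otimes C^2(k\tG)$, which makes $\Phi=1$. It has degree $0$, so it does not disturb the previous steps. Thus we may assume that $H'$ is a graded bialgebra.

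The dual algebra of $H'_0$ lifts $\bar R^{\tG}$. Lift the primitive idempotents of the latter to a complete system of orthogonal idempotents. These form a basis, so the dual algebra is $R^{\tG}$. As $R$ is local, it follows that each $\gamma\in\tG$ has exactly one group-like lift in $H'_0$, and that these lifts form a basis. By uniqueness, they multiply as in $\tG$, and the lift of $z$ is $z'$. We identify $H'_0$ with $R\tG$.

{\em Step 4: degree one.} The coproduct makes $H'_1$ a bicomodule over $R\tG$. Hence it is the direct sum of the modules
$$
H'_1(\beta,\gamma)=\{x\in H'_1\mid\Delta x=\beta\otimes x+x\otimes\gamma\},\qquad\beta,\gamma\in\tG .
$$
Set $V=H'_1(g,1)$. It is free, and it reduces to the module $\bar V$ of $\bar\rho$. Lift the given basis of $\bar V$ to a basis $v_1,\ldots,v_n$ of $V$.

Right multiplication by $\gamma$ is a map of free modules $V\to H'_1(g\gamma,\gamma)$. It is an isomorphism modulo $I$, hence an isomorphism. Left multiplication by $\gamma$ maps $V$ to the same module. Therefore
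$$
\gamma v=\rho(\gamma)(v)\,\gamma
$$
for a unique operator $\rho(\gamma)$ on $V$. By uniqueness, $\rho$ is a representation of $\tG$. It lifts $\bar\rho$, and $\rho(z)=\zeta$ by the definition of $H'_1$.

{\em Step 5: the relations in the exterior case.} Write $\rho(g)=-1+\nu$, where $\nu\in I\End V$. Let $v\in V$. Since $v^2$ vanishes modulo $I$, we have
$$
v^2=\sum_{a<b,\ \gamma}\lambda_{ab\gamma}\,v_av_b\gamma,\qquad\lambda_{ab\gamma}\in I .
$$
Apply $\Delta$ and take the components of bidegree $(1,1)$. On the left we get $(vg+gv)\otimes v$, so that
$$
\nu(v)g\otimes v=\sum\lambda_{ab\gamma}\,(v_ag\gamma\otimes v_b\gamma-v_bg\gamma\otimes v_a\gamma)
$$
in $I\otimes H\otimes H$. Looking at the second tensor factor, we see that $\lambda_{ab\gamma}=0$ for $\gamma\neq1$. What remains is
\begin{equation}\label{alt}
\nu(v)\otimes v=\sum_{a<b}\lambda_{ab1}\,(v_a\otimes v_b-v_b\otimes v_a).
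\end{equation}
Hence $\nu(v)\cdot v=0$ in $I\otimes\Sym^2(V\otimes_Rk)$. The symmetric algebra has no zero divisors, so $\nu(v)=0$ for each basis vector $v$. Thus $\nu=0$ and $\rho(g)=-1$. Now (\ref{alt}) shows that $v^2=0$ for all $v\in V$.

{\em Step 6: the relations in the truncated case.} Here $p\in I$, and the $v_a$ are primitive. The element $w=v_a^p$ lies in $I\otimes H$, and the binomial formula gives
$$
\partial w=-p\otimes c(v_a)\quad\text{in } I\otimes C^2(H).
$$
By Lemma \ref{cohom}, $c(v_a)$ is not a coboundary. Hence $p=0$ in $R$. The elements $v_a^p$ and $v_av_b-v_bv_a$ are now primitive, they lie in $I\otimes H$, and their degrees are at least $2$. By the same Lemma, they vanish.

In both cases we have checked the defining relations of $H(\rho)$ in $H'$, and we know the coproducts of the generators. This gives a map of bialgebras $H(\rho)\to H'$. It is the identity modulo $I$, so it is an isomorphism.
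\end{proof}

\begin{Corollary}\label{keytw}
In the same setting, let $\bar J$ be a twist of $H(\bar\rho)$, and let $H'$ be a quasi-bialgebra over $R$ with $H'/IH'=H(\bar\rho)^{\bar J}$. Then $p=0$ in $R$ in the truncated case. There are lifts $\rho$ and $J$ of $\bar\rho$ and $\bar J$, and an isomorphism $H(\rho)^J\to H'$ which is the identity modulo $I$.
\end{Corollary}

\begin{proof}
Lift $\bar J$ to a twist $J_1$ of $H'$, and apply the Proposition to $H'$ twisted by $J_1^{-1}$.
\end{proof}

\subsection{From representations to bialgebras}

\begin{Proposition}\label{tobialg}
Let $\rho_0$ be a point of $\rep_n(\Gamma)$. Let $b\in\bialg_d$ be the point given by $H(\rho_0)$ in the exterior case. Then $(\rep_n(\Gamma),\rho_0)$ and $(\bialg_d,b)$ have the same singularity.
\end{Proposition}

\begin{proof}
Let $Y$ be the scheme of triples $(\rho,J,u)$, where $\rho\in\rep_n(\Gamma)$, $J$ is a twist of $H(\rho)$ with $\Phi^J=1$, and $u\in\GL_d$. Set $y=(\rho_0,1,1)$.

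Transporting the structure of $H(\rho)^J$ by means of $u$, we get a morphism $Y\to\bialg_d$. It is smooth by \ref{small}, \ref{roots}, and Corollary \ref{keytw}.

Let us check that the projection $Y\to\rep_n(\Gamma)$ is smooth at $y$. We are given $\rho$ over $R$ and a twist $\bar J$ of $H(\bar\rho)$ such that $\Phi^{\bar J}=1$ and $\bar J\equiv1$ modulo $\m$. Choose any lift $J$. The quasi-bialgebra $H(\rho)^J$ has $\Phi\equiv1$ modulo $I$, and its reduction modulo $\m$ is untwisted. By Lemmas \ref{cobar} and \ref{cohom}, we can achieve $\Phi^J=1$ by replacing $J$ with $(1+j)J$, where $j\equiv0$ modulo $I$.
\end{proof}

\subsection{From representations to group schemes}

Let $\Gamma$ be a group, and consider the truncated case.

\subsubsection{}
For $\lambda=(\lambda_1,\ldots,\lambda_n)$ set
$$
F(\lambda)=\prod_a\big(1+\lambda_a\,c(v_a)\big).
$$
We have $c(v_a)^2=0$ for degree reasons, so $F(\lambda)$ is a twist. It is invariant under the flip of the two factors.

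Let us check that $\Phi^{F(\lambda)}=1$. As the $v_a$ commute, we may assume $n=1$. Write $c=c(v_1)$ and
$$
A=1\otimes c,\quad B=(1\otimes\Delta)c,\qquad A'=c\otimes1,\quad B'=(\Delta\otimes1)c .
$$
We need $A+B=A'+B'$ and $AB=A'B'$. The first identity says that $\partial c=0$. All four elements have square zero, so squaring the first identity gives the second one for odd $p$. For $p=2$, both products have degree $4$ in three variables of square zero, and they vanish.

Thus $H(\rho)^{F(\lambda)}$ is a cocommutative bialgebra. It is a Hopf algebra at $\lambda=0$, hence also nearby.

\begin{Proposition}\label{togrp}
Let $\rho_0$ be a point of $\rep_n(\Gamma)\otimes\F_p$. Let $b\in\grp_d$ be the point given by $H(\rho_0)$ in the truncated case. Then $(\rep_n(\Gamma)\otimes\F_p,\rho_0)$ and $(\grp_d,b)$ have the same singularity.
\end{Proposition}

\begin{proof}
Let $Y=(\rep_n(\Gamma)\otimes\F_p)\times\mathbb{A}^n\times\GL_d$ and $y=(\rho_0,0,1)$. Near $y$ we have a morphism $Y\to\grp_d$, which sends $(\rho,\lambda,u)$ to $H(\rho)^{F(\lambda)}$ transported by $u$. It suffices to show that it is smooth at $y$.

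Let $H'$ be a cocommutative bialgebra over $R$ which lifts $H(\bar\rho)^{F(\bar\lambda)}$, where $\bar\lambda\equiv0$ modulo $\m$. Set $H=H'\otimes_Rk$. By Corollary \ref{keytw}, $p=0$ in $R$, and we may assume that $H'=H(\rho)^J$, where $J$ lifts $F(\bar\lambda)$. Choose a lift $\lambda$ and write
$$
J=F(\lambda)+j=(1+j)F(\lambda),\qquad j\in I\otimes C^2(H).
$$
Both $J$ and $F(\lambda)$ give $\Phi=1$, so $\partial j=0$ by Lemma \ref{cobar}. By Lemma \ref{cohom},
$$
j=\sum_{a<b}t_{ab}\,v_a\otimes v_b+\sum_a\lambda'_a\,c(v_a)+\partial h,
$$
where $t_{ab},\lambda'_a\in I$ and $h\in I\otimes C^1(H)$.

Let $j^{21}$ be the flip of $j$. Since both twisted coproducts are cocommutative, $j-j^{21}$ commutes with $\Delta(H)$, and in particular with $z\otimes z$. But $c(v_a)$ and $\partial h$ are invariant under the flip, so
$$
j-j^{21}=\sum_{a<b}t_{ab}\,(v_a\otimes v_b-v_b\otimes v_a).
$$
Conjugation by $z\otimes z$ multiplies this element by $\zeta^2\neq1$. Hence all $t_{ab}$ vanish.

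Replacing $\lambda$ with $\lambda+\lambda'$, we get $J=F(\lambda)+\partial h$. By (\ref{gauge}), conjugation by $1+h$ is an isomorphism $H(\rho)^{F(\lambda)}\to H'$. It is the identity modulo $I$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\subsubsection{}
We may assume that $S$ is affine. Construct $\Q$ and $n$ as in \ref{quiver}; they do not depend on $\ell$. Choose a prime $\ell$ which satisfies (\ref{large}) and differs from the characteristic of the given point. If a positive integer $N$ vanishes on $S$, take $\ell$ prime to $N$ and let $\Gamma$ be the group. Otherwise let $\Gamma$ be the monoid.

We have smooth morphisms
$$
S\longleftarrow\GL_n\times(\Q\otimes\Omega)\longrightarrow\rep_n(\Gamma),
$$
and $s$ lies in the image of the left one. So $(S,s)$ has the same singularity as $\rep_n(\Gamma)$ at some point. Proposition \ref{tobialg} now gives 1) and 2).

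If $p=0$ on $S$, the middle scheme is a scheme over $\F_p$, and it is smooth over $\rep_n(\Gamma)\otimes\F_p$. Proposition \ref{togrp} then gives 3).

\subsubsection{}
Let us prove 4). Choose a map $\Omega\to k$ and a point $q_0\in\Q(k)$ over $\sigma$. Let $H=H(\rho_{q_0})$ in the exterior case.

Let $x\in S(R)$ lift $\sigma$. As $\pi$ is smooth, there is a lift $q\in\Q(R)$ of $q_0$ with $\pi(q)=x$. Assign to $x$ the class of $H(\rho_q)$ in $\Def_H(R)$. By \ref{orbits}, this class does not depend on $q$. The resulting map is therefore natural in $R$.

{\em Surjectivity.} We use induction on the length of $R$. Let $H'$ be a deformation over $R$, and let $R\to R/I$ be a small extension with $I\neq0$. By induction, and because twists lift, we may assume that $H'/IH'=H(\rho_{\bar q})$. By Proposition \ref{key}, $H'$ is equivalent to $H(\rho)$ for a lift $\rho$ of $\rho_{\bar q}$. By Proposition \ref{reps}, $\rho=u\rho_qu^{-1}$, where $q$ lifts $\bar q$ and $u\equiv1$ modulo $I$. So $H'$ is equivalent to $H(\rho_q)$.

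{\em Injectivity.} Let $f:H(\rho_q)\to H(\rho_{q'})^J$ be an equivalence. We will modify $f$ and $J$ by means of (\ref{gauge}). The element
$$
u=\frac1\ell\sum_{r\in\Z/\ell}z^rf(z)^{-r}
$$
is congruent to $1$ modulo $\m$, and it satisfies $\eps(u)=1$ and $uf(z)u^{-1}=z$. So we may assume that $f(z)=z$. Then $f$ preserves degrees, and $J$ commutes with $z\otimes z$. Hence $J\in R\tG\otimes R\tG$.

Suppose that $J\equiv1$ modulo $\m^r$, where $r\geq1$. As $\Phi^J=1$, the class of $J-1$ in $(\m^r/\m^{r+1})\otimes C^2(k\tG)$ is a cocycle. By Lemma \ref{cohom}, it equals $\partial h$. Lift $h$ to $\m^rC^1(R\tG)$ and apply (\ref{gauge}) with $u=1-h$. This keeps $f(z)=z$ and makes $J\equiv1$ modulo $\m^{r+1}$. After finitely many steps, $J=1$.

Now $f$ is an isomorphism of graded bialgebras, congruent to the identity. It fixes each $\gamma\in\tG$, by the uniqueness of group-like lifts in degree zero. Hence it preserves the module $V$ of elements of degree one with $\Delta v=v\otimes1+g\otimes v$. On $V$ it intertwines $\rho_q$ with $\rho_{q'}$. By Proposition \ref{reps}, $\pi(q)=\pi(q')$.

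The bialgebras $H(\rho_q)$ are Hopf algebras when $\Gamma$ is a group. The Theorem is proved.

\section{Relation to obstructions and to lifting problems}

Being reduced, normal, or Cohen--Macaulay are properties which ascend and descend along smooth morphisms. So each of them fails for $\bialg_d\otimes\mathbb{Q}$, for $\hopf_d$, and for $\grp_d$, for suitable $d$. Taking $S=\Spec\Z[x]/(x^2)$ or $S=\Spec\F_p[x]/(x^2)$, we get irreducible components which are nowhere reduced.

Next, the obstructions of \cite{GS} can first appear at any order.

\begin{Corollary}
Let $k$ be an algebraically closed field, and let $m\geq2$. There is a finite-dimensional bialgebra over $k$ with a deformation over $k[t]/t^2$ which extends to a bialgebra over $k[t]/t^m$, but does not extend to $k[t]/t^{m+1}$, even as a quasi-bialgebra. If $k$ has positive characteristic, it can be chosen to be a Hopf algebra.
\end{Corollary}

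\begin{proof}
Apply part 4) of Theorem \ref{main} to $\Z[x]/(x^m)$, or to $\F_p[x]/(x^m)$, and take the deformation $x=t$. An element congruent to $t$ modulo $t^2$ has $m$-th power zero in $k[t]/t^m$, but not in $k[t]/t^{m+1}$.
\end{proof}

Finally, take $S=\Spec\Z/p^m$ in part 4). We see that, without semisimplicity, the lifting theorem of \cite{EG} can fail at any prescribed stage.

\begin{Corollary}
For every prime $p$ and every $m\geq1$ there is a finite-dimensional Hopf algebra over $\overline{\F}_p$ with the following property. It lifts to an Artin local ring $R$ with residue field $\overline{\F}_p$ if and only if $p^m=0$ in $R$. In particular, it lifts to the Witt vectors of length $m$, but not to those of length $m+1$.
\end{Corollary}

\begin{thebibliography}{EGA}

\bibitem[AEG]{AEG} N. Andruskiewitsch, P. Etingof, S. Gelaki, {\em Triangular Hopf algebras with the Chevalley property}, Michigan Math. J. 49 (2001), 277--298.

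\bibitem[BD]{BD} M. Batanin, A. Davydov, {\em Cosimplicial monoids and deformation theory of tensor categories}, arXiv:2003.13039.

\bibitem[CY]{CY} L. Crane, D. Yetter, {\em Deformations of (bi)tensor categories}, arXiv:q-alg/9612011.

\bibitem[Do]{Do} K. Dorobisz, {\em The inverse problem for universal deformation rings and the special linear group}, Trans. Amer. Math. Soc. 368 (2016), 8597--8613.

\bibitem[Dr]{Dr} V. Drinfeld, {\em Quasi-Hopf algebras}, Leningrad Math. J. 1 (1990), 1419--1457.

\bibitem[EM]{EM} T. Eardley, J. Manoharmayum, {\em The inverse deformation problem}, Compositio Math. 152 (2016), 1725--1739.

\bibitem[EG]{EG} P. Etingof, S. Gelaki, {\em On finite-dimensional semisimple and cosemisimple Hopf algebras in positive characteristic}, Internat. Math. Res. Notices 1998, no. 16, 851--864.

\bibitem[ENO]{ENO} P. Etingof, D. Nikshych, V. Ostrik, {\em On fusion categories}, Ann. of Math. 162 (2005), 581--642.

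\bibitem[GS]{GS} M. Gerstenhaber, S. Schack, {\em Bialgebra cohomology, deformations, and quantum groups}, Proc. Nat. Acad. Sci. USA 87 (1990), 478--481.

\bibitem[EGA]{EGA} A. Grothendieck, {\em \'El\'ements de g\'eom\'etrie alg\'ebrique IV, quatri\`eme partie}, Publ. Math. IH\'ES 32 (1967).

\bibitem[J]{J} J. Jelisiejew, {\em Pathologies on the Hilbert scheme of points}, Invent. Math. 220 (2020), 581--610.

\bibitem[KM]{KM} M. Kapovich, J. Millson, {\em On representation varieties of Artin groups, projective arrangements and the fundamental groups of smooth complex algebraic varieties}, Publ. Math. IH\'ES 88 (1998), 5--95.

\bibitem[Mn]{Mn} N. Mn\"ev, {\em The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. 1346, Springer, 1988, 527--543.

\bibitem[OM]{OM} F. Oort, D. Mumford, {\em Deformations and liftings of finite, commutative group schemes}, Invent. Math. 5 (1968), 317--334.

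\bibitem[St]{St} D. \c{S}tefan, {\em The set of types of $n$-dimensional semisimple and cosemisimple Hopf algebras is finite}, J. Algebra 193 (1997), 571--580.

\bibitem[TO]{TO} J. Tate, F. Oort, {\em Group schemes of prime order}, Ann. Sci. \'Ecole Norm. Sup. (4) 3 (1970), 1--21.

\bibitem[V]{V} R. Vakil, {\em Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. 164 (2006), 569--590.

\end{thebibliography}

\end{document}
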